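\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\RR}{\mathbf{R}}
\renewcommand{\SS}{\mathbf{S}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{clai}[theo]{Claim}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Dimension-free rigidity of ancient flows]{Dimension-free rigidity of low area ancient flows in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
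We prove two theorems on closed ancient mean curvature flows in $\SS^n$ whose constants depend on neither the dimension nor the codimension. If the backward limit of the area is less than $19/18$ times that of an equator, the flow is a steady or shrinking round sphere. If this ratio is at most $\Lambda<2$, the codimension of the flow is bounded in terms of $\Lambda$ alone; the threshold $2$ is optimal. Along the way we show that every nonflat stationary integral cone has density at least $19/18$.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

\subsection{Mean curvature flow}

Let $(\Sigma_t)_{t\le0}$ be an ancient mean curvature flow of closed embedded $m$-dimensional submanifolds of the unit sphere $\SS^n\subset\RR^{n+1}$, $1\le m<n$. Area decreases along the flow, so we may set
\[ \Theta_\infty:=\lim_{t\to-\infty}\frac{\Area(\Sigma_t)}{\Area(\SS^m)}. \]
Call the flow \emph{round} if $\Sigma_t=\SS^n\cap(E+e^{mt}v)$ for an $(m+1)$-dimensional subspace $E$ and a vector $v\perp E$, possibly zero. Its \emph{codimension} is the least $k$ such that it stays in a great $\SS^{m+k}$.

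Several conditions are known to force an ancient flow to be round:
\begin{itemize}
\item For hypersurfaces, suitable curvature pinching suffices (Huisken--Sinestrari \cite{HS}), as does convexity (Bryan--Louie \cite{BL}, Bryan--Ivaki--Scheuer \cite{BIS}).
\item In any codimension, Choi--Mantoulidis \cite[Theorem 1.1]{CM} proved that $\Theta_\infty<1+\delta(n)$ suffices. Their $\delta(n)>0$ comes from Allard's regularity theorem and is not explicit.
\end{itemize}

Minimal submanifolds are steady flows, so the size of $\delta$ is tied to a classical question: by how much must the area of a minimal submanifold exceed that of an equator? The model examples are the minimal Clifford products $\SS^p(\sqrt{p/m})\times\SS^{m-p}(\sqrt{1-p/m})$. Let $\vartheta_m\Area(\SS^m)$ be the least of their areas. The numbers $\vartheta_m$ decrease strictly from $\vartheta_2=\pi/2$ to $\sqrt2$.
\begin{itemize}
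\item In codimension one the answer is $\vartheta_m$. This is due to Marques--Neves \cite{MN} for $m=2$, and is proved for all $m$ in a recent preprint of OpenAI \cite{OAI}. See also Ilmanen--White \cite{IW}.
\item In arbitrary codimension, Cheng--Li--Yau \cite{CLY} found an explicit gap that decays very rapidly in $m$. Ge--Li \cite{GL} recently improved it to about $[110m(m+2)^2]^{-1}$.
\item Wang--Xie \cite{WX} proved that the area ratio exceeds $\vartheta_m$ if $m\ge4$ and the codimension is at least $2m-1$. Their lower bounds grow linearly in the codimension, at a rate of order $1/m$. For ancient flows in Euclidean space, Colding--Minicozzi \cite{ColdingMinicozzi} bounded the codimension in terms of the entropy and $m$.
\end{itemize}

Outside of codimension one, all of these estimates degenerate as $m\to\infty$. Our first result shows that the constant of Choi--Mantoulidis can be taken to be absolute:

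\begin{theo} \label{theo:gap}
For all $m$ and $n$, an ancient flow with $\Theta_\infty<1+\frac1{18}$ is round.
\end{theo}

The Clifford products show that $\frac1{18}$ cannot be replaced by any number larger than $\sqrt2-1$. Our second result concerns the entire range of area ratios below $2$:

\begin{theo} \label{theo:codim}
For every $\Lambda<2$ there is an integer $k(\Lambda)$ such that, for all $m$ and $n$, an ancient flow with $\Theta_\infty\le\Lambda$ has codimension at most $k(\Lambda)$.
\end{theo}

This fails for $\Lambda=2$: two disjoint equators in $\SS^{2m+1}$ form a steady flow of codimension $m+1$. To our knowledge both theorems are new even for minimal submanifolds. Together with \cite{OAI}, Theorem \ref{theo:codim} gives the Clifford threshold outside of finitely many codimensions:

\begin{coro} \label{coro:clifford}
There is an absolute constant $k_0$ with the following property. If $m\ge2$ and $\Theta_\infty<\vartheta_m$ (in particular, if $\Theta_\infty\le\sqrt2$), then the flow is round or its codimension lies in $\{2,\dots,k_0\}$.
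\end{coro}

For flows of hypersurfaces this is sharp in every dimension. It is the only statement of the paper whose proof uses \cite{OAI}.

\begin{rema}
We expect that $\Theta_\infty\le\sqrt2$ always implies roundness, which would be the optimal dimension-free form of Theorem \ref{theo:gap}. We do not prove this: in codimensions $2,\dots,k_0$ we only reach $19/18$, and we have not computed $k_0$. With the threshold $\vartheta_m$, some exceptional codimension is unavoidable, since the Veronese surface in $\SS^4$ has area ratio $3/2<\vartheta_2$.
\end{rema}

\subsection{Minimal cones}

Both theorems come from results on the cone over a backward limit of the flow. See Sections \ref{sec:background} and \ref{sec:spectrum} for the terminology.

\begin{theo} \label{theo:cone}
A stationary integral cone of any dimension and codimension, with density less than $19/18$, is a multiplicity one plane.
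\end{theo}

By Allard's theorem, a stationary integral varifold is therefore regular at every point of density less than $19/18$.

\begin{theo}[cf.\ Theorem \ref{theo:spectrum}]
On a $d$-dimensional stationary integral cone that is a cycle mod $2$ and has density at most $\Lambda<2$, the Ornstein--Uhlenbeck operator has at most $d+k_1$ eigenvalues in $[0,1+\eta]$. Here $k_1$ and $\eta>0$ depend only on $\Lambda$.
\end{theo}

\subsection*{Outline of paper and some motivation}

Section \ref{sec:background} collects background. Theorem \ref{theo:cone} is proved in Section \ref{sec:gap}, the eigenvalue count in Section \ref{sec:spectrum}, and the results on flows in Section \ref{sec:mcf}. Appendix \ref{sec:recursion} solves a recursion.

Like Ge--Li \cite{GL}, we prove Theorem \ref{theo:cone} by bounding from below the error term in a monotonicity formula centered at a point of maximal curvature. They do so through a pointwise bound on $\nabla A$. We instead integrate three divergence identities against powers of a height function. These weights satisfy a discrete heat equation, and the resulting recursion is uniform in $m$.

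The eigenvalue count starts from the heat kernel comparison of \cite{CLY}. That comparison bounds the Fisher information of the heat kernel by its Euclidean value plus an error that is independent of the dimension. Each extra low eigenfunction contributes to this error. Hypercontractivity, which comes from Brendle's logarithmic Sobolev inequality \cite{Brendle}, prevents many eigenfunctions from making the same contribution. The passage to flows uses the growth of a Gram determinant, a device familiar from the study of harmonic functions of polynomial growth \cite{Li, ColdingMinicozzi}.

\section{Background and notation} \label{sec:background}

\subsection{Cones} \label{sec:cones}

A \emph{cone} is a nonzero stationary integral $d$-varifold $\bC$ in $\RR^N$ that is invariant under dilations. It is \emph{flat} if it is a multiplicity one plane. Its density $\Theta$ is the area of its link divided by $\Area(\SS^{d-1})$. We use the following standard facts \cite{Simon}.

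By monotonicity, all area ratios of $\bC$, with any center, are at most $\Theta$. Hence
\begin{equation} \label{eq:gaussian}
\int(2\pi s)^{-d/2}e^{-|y-x|^2/2s}\,d\Vert\bC\Vert(y)\le\Theta,\qquad x\in\RR^N,\ s>0.
\end{equation}
A tangent cone to $\bC$ at a point $x\ne0$ splits as $\RR\times\bC'$, where $\bC'$ is a $(d-1)$-dimensional cone in $\RR^{N-1}$ of density at most $\Theta$. If every such $\bC'$ is flat, Allard's theorem shows that the link is a smooth closed embedded minimal submanifold of multiplicity one. If moreover $d\ge2$ and $\Theta<2$, the link is connected. A $1$-dimensional cone consists of $2\Theta$ rays, counted with multiplicity, and is flat if $\Theta<3/2$.

We call $\bC$ \emph{cyclic} if its associated mod $2$ chain has no boundary. This property passes to tangent cones \cite{White09}, and so to the cones $\bC'$.

\begin{lemm} \label{lemm:singular}
Let $\bC$ be cyclic with $\Theta<2$. If $d\le2$, then $\bC$ is flat. In general, its singular set has Hausdorff dimension at most $d-3$.
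\end{lemm}
\begin{proof}
If $d=1$, the number of rays is even and less than $4$, so $\bC$ is flat. If $d=2$, the link is therefore a smooth connected geodesic. The last assertion follows by dimension reduction.
\end{proof}

\subsection{Backward limits}

\begin{lemm} \label{lemm:limit}
Suppose $\Theta_\infty<2$ and $t_i\to-\infty$. Along a subsequence, the area measures of $\Sigma_{t_i}$ converge to that of a stationary integral varifold $T$ in $\SS^n$. The cone over $T$ is cyclic and has density $\Theta_\infty$. The convergence is smooth on compact subsets of the regular part of $T$.
\end{lemm}
\begin{proof}
We argue as in \cite[Section 5]{CM}. The flows $\Sigma_{t+t_i}$ subconverge to an eternal integral Brakke flow \cite{Ilmanen}. It has constant area, so it is the static flow of a stationary varifold $T$. This varifold is a cycle mod $2$ by \cite[Theorem 4.2]{White09}. Its regular points have multiplicity one because $\Theta_\infty<2$, and White's local regularity theorem \cite{White05} gives smooth convergence near them.
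\end{proof}

\section{Density gap} \label{sec:gap}

The main step toward Theorem \ref{theo:cone} is the smooth case:

\begin{prop} \label{prop:smooth}
Let $S\subset\SS^n$ be a closed embedded minimal submanifold of dimension $m\ge2$ that is not totally geodesic. Then $\Area(S)\ge\frac{19}{18}\Area(\SS^m)$.
\end{prop}

\begin{proof}
All integrals are over $S$ unless indicated. Let $A$ be the second fundamental form of $S$ in $\SS^n$. Suppose $K:=\max|A|^2>0$ is attained at $p$, and set $\kappa:=\frac32K$. Simons's identity \cite{Simons} and the matrix inequality of Li--Li \cite{LiLi} give, in every codimension,
\begin{equation} \label{eq:simons}
\tfrac12\Delta|A|^2\ge m|A|^2-\tfrac32|A|^4\ge(m-\kappa)|A|^2.
\end{equation}
Evaluating at $p$ shows that $\kappa\ge m\ge2$.

Let $z(x):=\langle p,x\rangle$ and decompose $p=zx+\nabla z+\xi$, with $\xi$ normal to $S$ in $\SS^n$. Denote
\[ A^\xi:=\langle A,\xi\rangle,\qquad W:=A(\nabla z,\cdot),\qquad B_{ab}:=\sum_c\langle A_{ac},A_{bc}\rangle. \]
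Differentiating the decomposition gives $\nabla^2z=-zg+A^\xi$ and $\nabla^\perp\xi=-W$. The Codazzi equation and minimality give $\divg A=0$ and $\divg B=\frac12\nabla|A|^2$. Therefore
\begin{gather}
\Delta z=-mz,\qquad|\nabla z|^2=1-z^2-|\xi|^2, \label{eq:z}\\
\tfrac12\Delta|\xi|^2=|W|^2-|A^\xi|^2\ge|W|^2-K|\xi|^2. \label{eq:xi}
\end{gather}
For $f\in C^2(\RR)$, integrating $\divg(f'(z)B\nabla z)$ gives
\begin{equation} \label{eq:B}
\int f''(z)|W|^2=\int\tfrac12f(z)\Delta|A|^2+zf'(z)|A|^2-f'(z)\langle B,A^\xi\rangle.
\end{equation}
Note that $|\langle B,A^\xi\rangle|\le|A|^3|\xi|\le K|A||\xi|$.

From now on $j$ is a positive \emph{even} integer. Set
\[ \psi_j:=\frac{z_+^{j-1}}{c_j},\qquad c_j:=\int_{\SS^m}z_+^{j-1},\qquad\mu_j:=(j-1)(j+m-2), \]
where $\SS^m$ is an equator through $p$. For $j\ge4$, \eqref{eq:z} implies
\[ \Delta z_+^{j-1}=(j-1)(j-2)(1-|\xi|^2)z_+^{j-3}-\mu_jz_+^{j-1}. \]
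On $\SS^m$ the same formula holds with $\xi=0$, and integrating it there gives $c_j/c_{j-2}=(j-2)/(j+m-2)$. Thus, on $S$,
\begin{equation} \label{eq:heat}
\Delta\psi_j=\mu_j\big[(1-|\xi|^2)\psi_{j-2}-\psi_j\big],\qquad j\ge4.
\end{equation}
The function $z$ attains its maximum only at $p$, where its Hessian is $-g$. So $\psi_j$ converges to the unit point mass at $p$ as $j\to\infty$. Denote
\[ v_j:=\int|\xi|^2\psi_j,\quad w_j:=\int|W|^2\psi_j,\quad a_j:=\int|A|^2\psi_j,\quad\alpha_j:=\frac{j+1}{j+m-2}\cdot\frac{a_j}K. \]
In particular $\alpha_j\to1$.

\begin{clai} \label{clai:sum}
$\Area(S)/\Area(\SS^m)\ge1+v_2+v_4+\cdots$.
\end{clai}
\begin{proof}[Proof of claim]
Integrating \eqref{eq:heat} gives $\int\psi_{j-2}-\int\psi_j=v_{j-2}$, so the right hand side equals $\int\psi_2$. To bound this, consider the smooth function
\[ h(s):=(1-s^2)^{-m/2}\int_s^1(1-\sigma^2)^{m/2-1}\,d\sigma,\qquad s\in[0,1]. \]
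It satisfies $(1-s^2)h'=msh-1\le0$, as one sees by using $s\le\sigma$ under the integral. Let $f$ be the odd extension of $\frac1m(1-h/h(0))$. Then $f$ is $C^1$, $f'\ge0$, and by \eqref{eq:z}
\[ \divg(f(z)\nabla z)=\frac1{mh(0)}-|z|-f'(z)|\xi|^2. \]
So the average of $|z|$ over $S$ is at most $1/(mh(0))$, with equality for $\SS^m$. Since $\int z=0$, we have $\int z_+=\frac12\int|z|$, and the claim follows.
\end{proof}

\begin{clai} \label{clai:alpha}
$\alpha_j\ge1-\kappa/j$ for $j>\kappa$.
\end{clai}
\begin{proof}[Proof of claim]
Pair \eqref{eq:heat} with $|A|^2$. By \eqref{eq:simons}, $\mu_ja_{j-2}\ge(\mu_j+2m-2\kappa)a_j$. Since $\mu_j+2m=(j+1)(j+m-4)+6$, this implies
\[ \alpha_{j-2}\ge\Big(1-\frac{2\kappa}{(j+1)(j+m-4)}\Big)\alpha_j\ge\Big(1-\frac{2\kappa}{j(j-2)}\Big)\alpha_j. \]
Iterate this, using $\alpha_j\to1$ and $\sum_{i>j,\ i\text{ even}}\frac{2\kappa}{i(i-2)}=\frac\kappa j$.
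\end{proof}

\begin{clai} \label{clai:w}
For $j>\kappa$,
\[ w_j\ge\frac{K\alpha_{j+2}}{(j+1)(j+3)}\Big(j+m-2-\tfrac43(\kappa-2)\Big)_+-\frac K2v_j. \]
\end{clai}
\begin{proof}[Proof of claim]
Apply \eqref{eq:B} with $f(z)=z_+^{j+1}/c_{j+2}$, and recall that $c_j/c_{j+2}=(j+m)/j$. By \eqref{eq:simons} and Cauchy--Schwarz,
\[ (j+1)(j+m)w_j\ge(j+1+m-\kappa)a_{j+2}-(j+1)K\Big(\frac{j+m}ja_{j+2}v_j\Big)^{1/2}. \]
Substitute $a_{j+2}=\frac{j+m}{j+3}K\alpha_{j+2}$ and use $\sqrt{ab}\le\frac12(a+b)$:
\begin{align*}
w_j&\ge\frac{(j+1+m-\kappa)K\alpha_{j+2}}{(j+1)(j+3)}-K\Big(\frac{K\alpha_{j+2}}{j(j+3)}\,v_j\Big)^{1/2}\\
&\ge\frac{K\alpha_{j+2}}{(j+1)(j+3)}\Big(j+1+m-\frac{4\kappa}3-\frac\kappa{3j}\Big)-\frac K2v_j.
\end{align*}
Now use $\kappa/j<1$. We may take the positive part because $w_j\ge0$.
\end{proof}

Finally, pair \eqref{eq:heat} with $|\xi|^2$. By \eqref{eq:xi},
\[ \mu_j(v_{j-2}-v_j)\ge2w_j-2Kv_j. \]
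Insert Claims \ref{clai:alpha} and \ref{clai:w}, and use $3K=2\kappa$ and $j+m-2\ge j$. For every $j>\kappa$ we obtain
\begin{equation} \label{eq:recursion}
v_{j-2}\ge\Big(1-\frac{2\kappa}{j(j-1)}\Big)v_j+\frac{4\kappa(j+2-\kappa)}{3(j-1)(j+1)(j+2)(j+3)}\Big(1-\frac{4(\kappa-2)}{3j}\Big)_+.
\end{equation}
The dimension has disappeared. Lemma \ref{lemm:recursion} gives $\sum_jv_j\ge\frac1{18}$, and Claim \ref{clai:sum} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:cone}]
We induct on the dimension $d$ of the cone, using Section \ref{sec:cones}. The case $d=1$ was noted there. If $d\ge2$, the inductive hypothesis makes the link smooth, connected, and of multiplicity one. It is a great circle if $d=2$, and an equator if $d\ge3$ by Proposition \ref{prop:smooth}.
\end{proof}

\section{Low eigenvalues} \label{sec:spectrum}

Fix $\Lambda\in[1,2)$. Throughout this section $\bC$ is a cyclic cone in $\RR^N$ of dimension $d\ge3$ and density $\Theta\le\Lambda$. Its regular part $C$ has multiplicity one. Let $\Pi_x$ be the orthogonal projection onto $T_xC$, and set
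\[ d\gamma:=(2\pi)^{-d/2}e^{-|x|^2/2}\,d\cH^d|_C,\qquad\nu:=\gamma/\Theta,\qquad\cL:=\Delta_C-\langle x,\nabla\,\cdot\,\rangle. \]
Then $\nu$ is a probability measure, and $\Vert\cdot\Vert_p$ will denote the $L^p(\nu)$ norm. We regard gradients as $\RR^N$-valued functions. Matrices carry the Hilbert--Schmidt norm.

By Lemma \ref{lemm:singular} and the area ratio bounds, the singular set has zero capacity. So $C_c^\infty(C)$ is dense in $W^{1,2}(C,\nu)$. We use the Friedrichs extension of $\cL$. Its semigroup $P_t$ has a smooth symmetric kernel $p_t$ with respect to $\nu$, and $P_t1=1$. Since $C$ is a minimal cone, $\cL x_i=-x_i$. Consequently
\begin{equation} \label{eq:moments}
\int x\otimes x\,d\nu=\int\Pi_x\,d\nu,\qquad\int|x|^2\,d\nu=d,
\end{equation}
and the eigenvalue $1$ of $-\cL$ has multiplicity at least $d$. Our goal is:

\begin{theo} \label{theo:spectrum}
There are $\eta>0$ and $k_1$, depending only on $\Lambda$, such that $-\cL$ has at most $d+k_1$ eigenvalues in $[0,1+\eta]$, counted with multiplicity.
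\end{theo}

We always write $q:=e^{-t}$ and $\beta:=q/(1-q^2)$. The comparison object is the Mehler kernel
\[ \rho_t(x,y):=(1-q^2)^{-d/2}\exp\Big[\beta\Big(\langle x,y\rangle-\tfrac q2|x|^2-\tfrac q2|y|^2\Big)\Big]. \]

\begin{lemm} \label{lemm:functional}
Let $h:=12/(2-\Lambda)$ and $\lambda_*:=1/(4h^2)$.
\begin{enumerate}
\item $p_t\le\Theta\rho_t$. In particular, the spectrum of $\cL$ is discrete.
\item If $f\in W^{1,2}$ has median zero, then $\Vert f\Vert_1\le h\Vert\nabla f\Vert_1$. Moreover, $-\cL\ge\lambda_*$ on functions of mean zero.
\item $\Vert P_tf\Vert_{p'}\le2\Vert f\Vert_p$ whenever $p>1$ and $p'-1=e^{2t}(p-1)$.
\end{enumerate}
\end{lemm}
\begin{proof}
We have $\nabla_y\log\rho_t=\beta\,\Pi_y(x-qy)$. Using $\cL y=-y$ and $\cL|y|^2=2d-2|y|^2$, one computes
\begin{equation} \label{eq:super}
(\partial_t-\cL_y)\rho_t=\beta^2|x-\Pi_yx|^2\rho_t\ge0.
\end{equation}
For $0\le f\in C_c^\infty(C)$ let $R_tf(x):=\int\rho_t(x,y)f(y)\,d\gamma(y)$. Note that $\rho_t(x,y)\,d\gamma(y)$ is the measure in \eqref{eq:gaussian}, with center $qx$ and $s=1-q^2$. So $R_tf\to f$ locally uniformly as $t\to0$. Also $R_tf\to\int f\,d\gamma$ as $t\to\infty$.

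(1) This is the argument of \cite{CLY}. By \eqref{eq:super} and symmetry, $R_tf$ is a nonnegative supersolution. The maximum principle on an exhaustion of $C$ gives $P_tf\le R_tf$. Since $\int\rho_t(x,x)\,d\gamma<\infty$, the operator $P_t$ is trace class.

(2) We adapt the semigroup proof of the Gaussian Cheeger inequality \cite{Ledoux}. Integrating \eqref{eq:super} against $f$, and then in time, gives
\[ f(x)\le\int f\,d\gamma+\int_0^\infty\beta\int\rho_t(x,y)\,|\langle x-qy,\nabla f(y)\rangle|\,d\gamma(y)\,dt. \]
For a unit vector $u$, the inequality $|a|\le\cosh a$ and \eqref{eq:gaussian} give, after completing the square,
\[ \int\rho_t(x,y)|\langle x-qy,u\rangle|\,d\gamma(x)\le e^{1/2}\,\Theta\sqrt{1-q^2}. \]
Now $\int_0^\infty\beta\sqrt{1-q^2}\,dt=\pi/2$ and $\pi e^{1/2}<6$. So for every measurable $G\subset C$,
\[ \int_Gf\,d\gamma\le\gamma(G)\int f\,d\gamma+6\int|\nabla f|\,d\gamma. \]
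By density this holds for all $0\le f\in W^{1,2}$. If $G=\{f>0\}$ has $\nu(G)\le\frac12$, then $\gamma(G)\le\Lambda/2$, and so $\Vert f\Vert_1\le h\Vert\nabla f\Vert_1$. Now let $f$ have median zero. Applying this to $f_\pm$ gives the first assertion. Applying it to $f_\pm^2$, after truncation, gives $\Vert f\Vert_2\le2h\Vert\nabla f\Vert_2$ and hence the second.

(3) Brendle \cite{Brendle} proved that on a closed $d$-dimensional submanifold of Euclidean space, with the same Gaussian weight, every smooth $f$ with $\int f^2\,d\gamma=1$ satisfies
\[ \int f^2\log f^2\,d\gamma\le\int\big(2|\nabla f|^2+\tfrac12|\bH+x^\perp|^2f^2\big)\,d\gamma. \]
This applies to $f\in C_c^\infty(C)$, because a neighborhood of its support can be doubled to a closed submanifold of $\RR^{N+1}$. On $C$ we have $\bH=x^\perp=0$. Thus $\int f^2\log f^2\,d\nu\le2\Vert\nabla f\Vert_2^2+\log\Theta$ whenever $\Vert f\Vert_2=1$. By Gross's theorem (\cite{Gross}, \cite[Section 5.2]{BGL}), this implies $\Vert P_tf\Vert_{p'}\le\Theta^{1/p-1/p'}\Vert f\Vert_p$.
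\end{proof}

By (2), $C$ is connected, so $p_t>0$. For fixed $t$ let $(X,Y)$ be a random pair with law $p_t(x,y)\,d\nu(x)\,d\nu(y)$. Define the $\RR^N$-valued random variable
\[ r:=\nabla_x\log p_t(X,Y)-\beta(Y-qX). \]
It vanishes when $\bC$ is flat. The next lemma shows that it is small regardless of the dimension.

\begin{lemm} \label{lemm:fisher}
$\int_0^\infty\EE|r|^2\,dt\le\log\Theta<1$.
\end{lemm}
\begin{proof}
Differentiating under the integral gives
\begin{equation} \label{eq:score}
\EE[\phi(Y)\nabla_x\log p_t\mid X]=\nabla P_t\phi(X),\qquad\phi\in L^2.
\end{equation}
Take $\phi=1$ and $\phi=x_i$, and use $\EE[Y\mid X]=qX$. We get $\EE[r\mid X]=0$ and $\EE\langle\nabla_x\log p_t,Y-qX\rangle=qd$. By \eqref{eq:moments}, $\EE\langle X,Y\rangle=qd$ and $\EE|Y-qX|^2=(1-q^2)d$. Therefore
\[ \EE|r|^2=\EE|\nabla_x\log p_t|^2-\frac{q^2d}{1-q^2}. \]
For each $y$, the function $p_t(\cdot,y)$ is a bounded solution of the heat equation, by Lemma \ref{lemm:functional}(1). Its entropy $\int p_t\log p_t\,d\nu$ is nonnegative and dissipates at the rate $\int|\nabla p_t|^2/p_t\,d\nu$ (de Bruijn's identity; see \cite[Section 5.2]{BGL}). Integrating in $y$, we find for each $t_0>0$ that
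\[ \int_{t_0}^\infty\EE|\nabla_x\log p_t|^2\,dt\le\EE\log p_{t_0}\le\log\Theta+\EE\log\rho_{t_0}=\log\Theta-\tfrac d2\log(1-e^{-2t_0}), \]
where the last two expectations are taken at time $t_0$. The final term equals $\int_{t_0}^\infty\frac{q^2d}{1-q^2}\,dt$. Let $t_0\to0$.
\end{proof}

Set $\eps:=1/(8h)$. Fix $t_*\ge1$, depending only on $\Lambda$, such that $4te^{-\lambda_*t}\le\eps$ for all $t\ge t_*$. By Lemma \ref{lemm:fisher} we can choose a time, depending on the cone, with
\begin{equation} \label{eq:time}
t\in[t_*,t_*+1],\qquad\EE|r|^2\le1.
\end{equation}

\begin{lemm} \label{lemm:response}
Let $t$ satisfy \eqref{eq:time}, and let $\phi$ be an eigenfunction of $-\cL$ with eigenvalue $\lambda$. Put $\bar g:=\int\nabla\phi\,d\nu$ and $g:=\nabla\phi-\bar g$. Then $\bar g=\int x\phi\,d\nu$, which vanishes unless $\lambda=1$, and
\[ \big\Vert\,\EE[\phi(Y)r\mid X]-q^\lambda g\,\big\Vert_2\le\eps q\Vert g\Vert_2. \]
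\end{lemm}
\begin{proof}
The formula for $\bar g$ follows from $\cL x=-x$. By Lemma \ref{lemm:functional}(3), $\phi\in L^4$. Testing its equation with $\phi\min\{|x|,R\}^2$ and letting $R\to\infty$ shows that $x\phi\in W^{1,2}$. Since $\cL(x\phi)=-(1+\lambda)x\phi+2\nabla\phi$, Duhamel's formula gives
\begin{equation} \label{eq:covariance}
\EE[\phi(Y)(Y-qX)\mid X]=P_t(x\phi)-q^{1+\lambda}x\phi=2\int_0^te^{-(1+\lambda)(t-s)}P_s(\nabla\phi)\,ds.
\end{equation}
The contribution of $\bar g$ to the last integral is $(1-q^2)\bar g$, because $\bar g=0$ or $\lambda=1$. Combining this with \eqref{eq:score},
\[ \EE[\phi(Y)r\mid X]=q^\lambda g-2\beta\int_0^te^{-(1+\lambda)(t-s)}P_sg\,ds. \]
Here $\Vert P_sg\Vert_2\le e^{-\lambda_*s}\Vert g\Vert_2$ and $\beta\le2q$. So the last term has norm at most $4qte^{-\lambda_*t}\Vert g\Vert_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:spectrum}]
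Choose coordinates in which the matrix in \eqref{eq:moments} is diagonal. Its entries $\sigma_i$ lie in $[0,1]$ and sum to $d$.

\begin{clai} \label{clai:count}
At most $d+4\eps^{-2}e^{2t_*+2}$ of the $\sigma_i$ are $\ge\eps^2$.
\end{clai}
\begin{proof}[Proof of claim]
By \eqref{eq:covariance}, the covariance of $Y$ given $X$ is $2\int_0^te^{-2(t-s)}P_s\Pi\,ds$, which is at most the identity. Since $\EE[r\mid X]=0$, Cauchy--Schwarz gives
\[ \sum_i\big|\EE[Y_i\,r\mid X]\big|^2\le\EE[|r|^2\mid X]. \]
For $\phi=x_i$, Lemma \ref{lemm:response} has $g=\Pi e_i-\sigma_ie_i$ and $\Vert g\Vert_2^2=\sigma_i(1-\sigma_i)$. Thus $\frac14q^2\sum_i\sigma_i(1-\sigma_i)\le1$. To conclude, note that $1\le\sigma_i+\eps^{-2}\sigma_i(1-\sigma_i)$ whenever $\sigma_i\ge\eps^2$.
\end{proof}

Suppose the theorem is false. Complete the functions $1$ and $x_i/\sqrt{\sigma_i}$, $\sigma_i>0$, to an orthonormal eigenbasis. Discard $1$ and the linear functions counted in Claim \ref{clai:count}. Then for every $\ell$ we find a cone with orthonormal eigenfunctions $u_1,\dots,u_\ell$ such that
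\[ \lambda_*\le\lambda_i\le1+\tfrac1\ell,\qquad\Big|\int\nabla u_i\,d\nu\Big|\le\eps. \]
The cone, its dimension and its codimension may all depend on $\ell$. Limits below are taken as $\ell\to\infty$. Set
\[ U:=\ell^{-1/2}(u_1,\dots,u_\ell),\qquad\omega:=U/|U|, \]
with $\omega$ any unit vector where $U=0$. We have $\Vert U\Vert_2=1$. The norms $\Vert U\Vert_4$ are bounded, by Lemma \ref{lemm:functional}(3). Also,
\begin{equation} \label{eq:diffuse}
\iint\langle U(x),U(y)\rangle^2\,d\nu(x)\,d\nu(y)=1/\ell.
\end{equation}
Let $\zeta$ be a standard Gaussian vector in $\RR^\ell$.

\begin{clai} \label{clai:overlap}
$\Vert U-\omega\Vert_2\to0$. Moreover, for any times $t=t(\ell)$ in a compact subset of $(0,\infty)$, we have $\langle\omega(X),\omega(Y)\rangle-q\to0$ in probability.
\end{clai}
\begin{proof}[Proof of claim]
Fix $a,b>0$, and let $p:=1+q$, $G:=\{|U|\ge a\}$ and $f:=1_G\,e^{b\langle\zeta,\omega\rangle}$. By Lemma \ref{lemm:functional}(3) and H\"older's inequality, $\int fP_tf\,d\nu\le2\Vert f\Vert_p^2$. Average over $\zeta$, using Jensen's inequality on the right:
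\[ \EE\big[1_G(X)1_G(Y)e^{b^2(1+\langle\omega(X),\omega(Y)\rangle)}\big]\le2\Big(\iint_{G\times G}e^{p^2b^2(1+\langle\omega(x),\omega(y)\rangle)}\,d\nu\,d\nu\Big)^{1/p}. \]
By \eqref{eq:diffuse}, the right hand side is at most $2e^{pb^2}+o(1)$. Hence
\[ \limsup\EE\big[1_G(X)1_G(Y)e^{b^2(\langle\omega(X),\omega(Y)\rangle-q)}\big]\le2. \]
Since $b$ is arbitrary, $1_G(X)1_G(Y)(\langle\omega(X),\omega(Y)\rangle-q)_+\to0$ in probability. Since $a$ is arbitrary and $\Vert U\Vert_4$ is bounded, the random variable
\[ Z:=\langle U(X),U(Y)\rangle-q|U(X)||U(Y)| \]
satisfies $\EE Z_+\to0$. On the other hand, $\EE\langle U(X),U(Y)\rangle=\frac1\ell\sum_iq^{\lambda_i}\ge q^{1+1/\ell}$, while Lemma \ref{lemm:functional}(2) gives
\[ \EE\big[|U(X)||U(Y)|\big]\le1-(1-q^{\lambda_*})\Var|U|. \]
So $\EE Z\ge q(1-q^{\lambda_*})\Var|U|-o(1)$. It follows that $\Var|U|\to0$ and $\EE|Z|\to0$. The first limit means that $|U|\to1$ in $L^2$, and the claim follows.
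\end{proof}

From now on $t$ is as in \eqref{eq:time}.

\begin{clai} \label{clai:small}
$\big\Vert\,\EE[U(Y)\otimes r\mid X]\,\big\Vert_1\to0$.
\end{clai}
\begin{proof}[Proof of claim]
Since $\EE|r|^2\le1$, Claim \ref{clai:overlap} lets us replace $U(Y)$ by $\omega(Y)$. Since $\EE[r\mid X]=0$, we may further replace it by $\Omega:=\omega(Y)-q\omega(X)$. Let $(Y',r',\Omega')$ be a conditionally independent copy of $(Y,r,\Omega)$ given $X$. The pair $(Y,Y')$ has density $p_{2t}$. By Claim \ref{clai:overlap} at the times $t$ and $2t$,
\[ \langle\Omega,\Omega'\rangle=q^2-2q^2+q^2+o(1) \]
in probability. This quantity is bounded, so it tends to zero in $L^2$. By Cauchy--Schwarz,
\[ \big|\EE[\Omega\otimes r\mid X]\big|^2=\EE[\langle\Omega,\Omega'\rangle\langle r,r'\rangle\mid X]\le\EE[|r|^2\mid X]\;\EE[\langle\Omega,\Omega'\rangle^2\mid X]^{1/2}. \]
Therefore $\Vert\EE[\Omega\otimes r\mid X]\Vert_1\le(\EE\langle\Omega,\Omega'\rangle^2)^{1/4}\to0$.
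\end{proof}

We have $\Vert\nabla u_i\Vert_2^2=\lambda_i\le2$, so Lemma \ref{lemm:response} gives
\[ \big\Vert\,\EE[u_i(Y)r\mid X]-q^{\lambda_i}\nabla u_i\,\big\Vert_2\le3\eps q. \]
Averaging the squares over $i$ and using $q^{\lambda_i}\ge q^{1+1/\ell}$, we obtain
\[ q^{1+1/\ell}\Vert\nabla U\Vert_1\le\big\Vert\,\EE[U(Y)\otimes r\mid X]\,\big\Vert_1+3\eps q. \]
Thus $\limsup\Vert\nabla U\Vert_1\le3\eps=3/(8h)$, by Claim \ref{clai:small}.

For a lower bound, apply Lemma \ref{lemm:functional}(2) to $\langle\zeta,U\rangle$ minus its median, and average over $\zeta$:
\[ \sqrt{2/\pi}\iint|U(x)-U(y)|\,d\nu(x)\,d\nu(y)\le2h\Vert\nabla U\Vert_1. \]
By \eqref{eq:diffuse} and Claim \ref{clai:overlap}, the integrand tends to $\sqrt2$ in probability. So $\liminf\Vert\nabla U\Vert_1\ge1/(\sqrt\pi h)>3/(8h)$, a contradiction.
\end{proof}

\section{Mean curvature flow} \label{sec:mcf}

By \cite[Theorem 1.1]{CM}, an ancient flow with $\Theta_\infty=1$ is round. So to prove roundness it suffices to show that the cone in Lemma \ref{lemm:limit} is flat. For $m=1$ and $\Theta_\infty<2$ this holds by Lemma \ref{lemm:singular}.

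\begin{proof}[Proof of Theorem \ref{theo:gap}]
The cone in Lemma \ref{lemm:limit} has density $\Theta_\infty<19/18$. It is flat by Theorem \ref{theo:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:codim}]
Round flows have codimension at most $1$, so we may assume $m\ge2$. Put $d:=m+1$. The restriction to $\Sigma_t$ of a linear function $u$ satisfies $(\partial_t-\Delta)u=mu$. If it vanishes at one time, it vanishes at all later times. The linear span of $\Sigma_t$ is therefore nonincreasing in $t$, and is constant for $t\le t_0$, for some $t_0$. Identify this span with $\RR^N$. We must bound $N-d$.

\begin{clai} \label{clai:gram}
There is a backward limit $T$, as in Lemma \ref{lemm:limit}, whose regular part carries $L^2$-orthonormal functions $\phi_1,\dots,\phi_N\in W^{1,2}$ with $\sum_i\int|\nabla\phi_i|^2\le mN$.
\end{clai}
\begin{proof}[Proof of claim]
For $t\le t_0$, the matrix $Q(t):=\int_{\Sigma_t}x\otimes x$ is positive definite and bounded. Let $u_1,\dots,u_N$ be linear functions that are orthonormal in $L^2(\Sigma_t)$. Then
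\[ \tfrac d{dt}\log\det Q=2mN-D(t),\qquad D(t):=\sum_i\int_{\Sigma_t}\big(2|\nabla u_i|^2+|\bH|^2u_i^2\big), \]
where $\bH$ is the mean curvature vector in $\SS^n$. Since $\log\det Q$ is bounded above as $t\to-\infty$, there are times $t_\ell\to-\infty$ with $D(t_\ell)\le2mN+o(1)$. Apply Lemma \ref{lemm:limit} along these times.

On compact subsets of the regular part of $T$, the $u_i$ subconverge weakly in $W^{1,2}$, and strongly in $L^2$, to functions $\phi_i$. The energy bound follows by lower semicontinuity. The Michael--Simon inequality \cite{MS} gives
\[ \Vert u_i^2\Vert_{L^{m/(m-1)}(\Sigma_{t_\ell})}\le c(m,N)\int_{\Sigma_{t_\ell}}\big(|u_i||\nabla u_i|+(|\bH|+m)u_i^2\big), \]
and the right hand side is bounded in $\ell$. The singular set of $T$ has measure zero, so no $L^2$ mass is lost near it. Thus the $\phi_i$ are orthonormal.
\end{proof}

On the cone over $T$ define $f_i(x):=(\Area(T)/d)^{1/2}\,|x|\,\phi_i(x/|x|)$. By \eqref{eq:moments} these functions are orthonormal in $L^2(\nu)$, and
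\[ \sum_i\Vert\nabla f_i\Vert_2^2=\frac1d\sum_i\Big(1+\int|\nabla\phi_i|^2\Big)\le N. \]
By the variational principle, the lowest $N$ eigenvalues $\lambda_0,\dots,\lambda_{N-1}$ of $-\cL$ have sum at most $N$. Recall that the eigenvalue $1$ has multiplicity at least $d$. So Theorem \ref{theo:spectrum} shows that at most $k_1$ eigenvalues are less than $1$, and that at least $N-d-k_1$ of the first $N$ exceed $1+\eta$. Therefore
\[ 0\ge\sum_{i=0}^{N-1}(\lambda_i-1)\ge-k_1+\eta(N-d-k_1), \]
which gives $N-d\le k_1(1+1/\eta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:clifford}]
Take $k_0:=k(\pi/2)$. By Theorem \ref{theo:codim} it remains to treat flows in $\SS^{m+1}$. We use the main theorem of \cite{OAI}: for $l\ge2$, a closed connected minimal hypersurface of $\SS^{l+1}$ that is not totally geodesic has area at least $\vartheta_l\Area(\SS^l)$.

We show by induction on $d\le m+1$ that every $d$-dimensional cyclic cone in $\RR^{d+1}$ of density less than $\vartheta_m$ is flat. For $d\le2$ this is Lemma \ref{lemm:singular}. For $d\ge3$ the link is smooth, connected and of multiplicity one, by the inductive hypothesis. Its area ratio is less than $\vartheta_m\le\vartheta_{d-1}$, so it is an equator. In particular, the cone in Lemma \ref{lemm:limit} is flat.
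\end{proof}

\appendix

\section{A recursion lemma} \label{sec:recursion}

\begin{lemm} \label{lemm:recursion}
Let $\kappa\ge2$. Suppose $v_2,v_4,\ldots\ge0$ satisfy \eqref{eq:recursion} for all even $j>\kappa$. Then $\sum_jv_j\ge\frac1{18}$.
\end{lemm}
\begin{proof}
Set
\[ Q_j:=\Big(1-\frac\kappa j\Big)\Big(1-\frac\kappa{j+2}\Big)\Big(1-\frac\kappa{j+4}\Big),\qquad b_j:=\frac{Q_{j+2}-Q_j}{18}=\frac{\kappa(j+2-\kappa)(j+4-\kappa)}{3j(j+2)(j+4)(j+6)}. \]
Let $j>\kappa$ be even, so that $j\ge4$ and $\theta_j:=1-\frac{2\kappa}{j(j-1)}\in[0,1]$. Direct computation gives
\[ b_{j-2}-\theta_jb_j=\frac{4\kappa(j+2-\kappa)}{3(j-2)j(j+4)(j+6)}\Big[1-\frac{2\kappa}{j+2}+\frac\kappa{2j}\cdot\frac{j+4-\kappa}{j+2}\cdot\frac{j-2}{j-1}\Big]. \]
The last two fractions are at most $1$. Hence the bracket is at most
\[ 1-\frac{2\kappa}{j+2}+\frac\kappa{2j}\le1-\frac{4(\kappa-2)}{3j}. \]
Indeed, this inequality is equivalent to $\frac{4\kappa}{j+2}\le\frac{\kappa+16}6$, which follows from $j>\kappa$ and $\kappa^2-6\kappa+32>0$. Also, for $j\ge4$,
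\[ (j-2)j(j+4)(j+6)-(j-1)(j+1)(j+2)(j+3)=3j^3-j^2-43j+6>0. \]
So $b_{j-2}-\theta_jb_j$ is at most the last term in \eqref{eq:recursion}. That is,
\[ v_{j-2}-b_{j-2}\ge\theta_j(v_j-b_j). \]
Let $j_0\ge2$ be the even integer with $j_0\le\kappa<j_0+2$. Since $v_j-b_j\ge-b_j\to0$, iterating shows that $v_j\ge b_j$ for all $j\ge j_0$. Finally $Q_{j_0}\le0$ and $Q_j\to1$, so $\sum_{j\ge j_0}b_j\ge\frac1{18}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{Brendle} S.~Brendle. The logarithmic Sobolev inequality for a submanifold in Euclidean space. \emph{Comm. Pure Appl. Math.}, 75:449--454, 2022.

\bibitem{BIS} P.~Bryan, M.~N. Ivaki, and J.~Scheuer. On the classification of ancient solutions to curvature flows on the sphere. arXiv:1604.01694.

\bibitem{BL} P.~Bryan and J.~Louie. Classification of convex ancient solutions to curve shortening flow on the sphere. \emph{J. Geom. Anal.}, 26:858--872, 2016.

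\bibitem{CLY} S.-Y. Cheng, P.~Li, and S.-T. Yau. Heat equations on minimal submanifolds and their applications. \emph{Amer. J. Math.}, 106:1033--1065, 1984.

\bibitem{CM} K.~Choi and C.~Mantoulidis. Ancient gradient flows of elliptic functionals and Morse index. \emph{Amer. J. Math.}, 144:541--573, 2022. arXiv:1902.07697.

\bibitem{ColdingMinicozzi} T.~H. Colding and W.~P. Minicozzi, II. Complexity of parabolic systems. \emph{Publ. Math. IH\'ES}, 132:83--135, 2020.

\bibitem{GL} J.~Ge and F.~Li. Volume gap for minimal submanifolds in spheres, II. arXiv:2608.21144.

\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.}, 97:1061--1083, 1975.

\bibitem{HS} G.~Huisken and C.~Sinestrari. Convex ancient solutions of the mean curvature flow. \emph{J. Differential Geom.}, 101:267--287, 2015.

\bibitem{Ilmanen} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.}, 108(520), 1994.

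\bibitem{IW} T.~Ilmanen and B.~White. Sharp lower bounds on density for area-minimizing cones. \emph{Camb. J. Math.}, 3:1--18, 2015.

\bibitem{Ledoux} M.~Ledoux. Semigroup proofs of the isoperimetric inequality in Euclidean and Gauss space. \emph{Bull. Sci. Math.}, 118:485--510, 1994.

\bibitem{LiLi} A.-M. Li and J.~Li. An intrinsic rigidity theorem for minimal submanifolds in a sphere. \emph{Arch. Math.}, 58:582--594, 1992.

\bibitem{Li} P.~Li. Harmonic sections of polynomial growth. \emph{Math. Res. Lett.}, 4:35--44, 1997.

\bibitem{MN} F.~C. Marques and A.~Neves. Min-max theory and the Willmore conjecture. \emph{Ann. of Math. (2)}, 179:683--782, 2014.

\bibitem{MS} J.~H. Michael and L.~Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\RR^n$. \emph{Comm. Pure Appl. Math.}, 26:361--379, 1973.

\bibitem{OAI} OpenAI. The Solomon--Yau least-volume theorem. Preprint, September 2026. \url{https://github.com/openai/math}.

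\bibitem{Simon} L.~Simon. \emph{Lectures on geometric measure theory}. Australian National University, 1983.

\bibitem{Simons} J.~Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math. (2)}, 88:62--105, 1968.

\bibitem{WX} P.~Wang and Z.~Xie. Area gaps for minimal surfaces in spheres. arXiv:2610.28317.

\bibitem{White05} B.~White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math. (2)}, 161:1487--1519, 2005.

\bibitem{White09} B.~White. Currents and flat chains associated to varifolds, with an application to mean curvature flow. \emph{Duke Math. J.}, 148:41--62, 2009.

\end{thebibliography}

\end{document}
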